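\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\w}{\mathsf w}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}

\title{Optimality of the triangular lattice for Riesz polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borodachov, Hardin, Reznikov and Saff showed that for $s>2$ the $N$-point Riesz $s$-polarization constant of a surface $A$ is asymptotic to $\sigma_{s,2}(N/\HH_2(A))^{s/2}$, and they conjectured the value of $\sigma_{s,2}$. We prove their conjecture for every $s\ge20$. For these exponents, the triangular lattice is the unique periodic configuration of given density whose potential has the largest minimum. We also show that asymptotically optimal configurations on a smooth surface are locally hexagonal around all but $o(N)$ of their points. The range $2<s<20$ remains open.
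\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Kershner \cite{Ker}, the thinnest covering of the plane by equal disks has its centers on a triangular lattice. The polarization problem is a version of the covering problem in which every center, and not just the nearest one, helps to serve a given point. For a compact set $A\subset\R^p$, an $N$-point multiset $\omega_N$ and $s>0$, put
$$
U_s(y;\omega_N):=\sum_{x\in\omega_N}|y-x|^{-s},\qquad P_s(A;\omega_N):=\min_{y\in A}U_s(y;\omega_N).
$$
The \emph{$N$-point Riesz $s$-polarization constant} of $A$ is
$$
\PP_s(A;N):=\max_{\omega_N\subset A}P_s(A;\omega_N).
$$
A sequence $\{\omega_N\}$ in $A$ is \emph{asymptotically $s$-optimal} if $P_s(A;\omega_N)/\PP_s(A;N)\to1$.

Let $\HH_d$ be the Hausdorff measure normalized so that the unit $d$-cube has measure one, and let $s>d$. Borodachov, Hardin, Reznikov and Saff \cite{BHRS} proved that there is a constant $\sigma_{s,d}\in(0,\infty)$ such that
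\begin{equation}\label{BHRS}
\lim_{N\to\infty}\frac{\PP_s(A;N)}{N^{s/d}}=\frac{\sigma_{s,d}}{\HH_d(A)^{s/d}}
\end{equation}
for a class of $d$-dimensional sets. The class contains $[0,1]^d$ and every compact subset of a $d$-dimensional $C^1$ manifold whose relative boundary is $\HH_d$-null. They also proved that, if $\HH_d(A)>0$, the normalized counting measures of an asymptotically $s$-optimal sequence converge weak-star to $\HH_d|_A/\HH_d(A)$. Their main theorem allows weights as well.

The assumptions on $A$ were relaxed by Hardin, Petrache and Saff \cite{HPS}. Anderson, Reznikov, Vlasiuk and White \cite{ARVW} then established \eqref{BHRS} for every compact $(\HH_d,d)$-rectifiable set whose Minkowski content $\mathcal M_d(A)$ equals $\HH_d(A)$.

These results leave the constant undetermined. In dimension one, $\sigma_{s,1}=2(2^s-1)\zeta(s)$ by the work of Hardin, Kendall and Saff \cite{HKS}. To our knowledge, no value of $\sigma_{s,d}$ with $s>d\ge2$ has been found. Let $\Lambda\subset\R^2$ be the triangular lattice of covolume one, and set
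$$
\zeta_\Lambda(s):=\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s},\qquad \sigma_s^*:=\frac{3^{s/2}-1}{2}\,\zeta_\Lambda(s).
$$
It was conjectured in \cite[Section 2]{BHRS} that
\begin{equation}\label{conj}
\sigma_{s,2}=\sigma_s^*,\qquad s>2.
\end{equation}

The closest earlier results concern special competitors or the limit $s\to\infty$. Baernstein \cite{Bae} located the minima of the Gaussian potentials of $\Lambda$, which gives $\sigma_{s,2}\ge\sigma_s^*$. B\'etermin, Faulhuber and Steinerberger \cite{BFS} proved that $\Lambda$ is optimal among lattices, and Faulhuber \cite{Fau} proved that it is better than the honeycomb. The limit of $\sigma_{s,2}^{1/s}$ as $s\to\infty$ follows from \cite{ARVW} and Kershner's theorem.

Our aim is to compare $\Lambda$ with arbitrary configurations at a fixed exponent. We prove \eqref{conj} for all $s\ge20$, together with uniqueness and stability of the optimizer. We do not settle the conjecture for $2<s<20$.

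Section~\ref{S2} gives the consequences for surfaces, and Section~\ref{S3} states the main result, which concerns periodic configurations. Section~\ref{S4} discusses the related energy problem and the origin of some of our tools. The proofs occupy Sections~\ref{S5}--\ref{S10}.

\section{Some consequences of the main result}\label{S2}

The first consequence makes the asymptotics \eqref{BHRS} explicit.

\begin{theorem}\label{constant}
Let $s\ge20$. Then $\sigma_{s,2}=\sigma_s^*$, and $\PP_s([0,1]^2;N)\le\sigma_s^*N^{s/2}$ for every $N$. Consequently, if $A\subset\R^p$ is compact and $(\HH_2,2)$-rectifiable with $\mathcal M_2(A)=\HH_2(A)$, then
$$
\lim_{N\to\infty}\frac{\PP_s(A;N)}{N^{s/2}}=\frac{(3^{s/2}-1)\,\zeta_\Lambda(s)}{2\,\HH_2(A)^{s/2}}.
$$
\end{theorem}

The same value can be inserted in the weighted asymptotics of \cite{BHRS}.

\begin{example}
For the unit sphere in $\R^3$ and $s\ge20$,
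$$
\lim_{N\to\infty}\frac{\PP_s(\mathbb S^2;N)}{N^{s/2}}=\frac{(3^{s/2}-1)\,\zeta_\Lambda(s)}{2\,(4\pi)^{s/2}}.
$$
\end{example}

The weak-star limit describes optimal points at the scale of $A$. The second consequence describes them at the scale of their spacing.

\begin{defin}
A point $x$ of a multiset $\omega$ is \emph{$(\delta,\ep)$-hexagonal} if exactly six further points of $\omega$, counted with multiplicity, lie within distance $3\delta/2$ of $x$, and these can be labeled $y_1,\dots,y_6,y_7=y_1$ so that all the distances $|x-y_j|$ and $|y_j-y_{j+1}|$ lie in $[(1-\ep)\delta,(1+\ep)\delta]$.
\end{defin}

\begin{theorem}\label{local}
Let $s\ge20$, and let $A$ be a compact subset of a two-dimensional $C^1$ manifold in $\R^p$, with $\HH_2(A)>0$ and $\HH_2$-null relative boundary. Put
$$
\delta_N:=\Big(\frac{2\HH_2(A)}{\sqrt3\,N}\Big)^{1/2}.
$$
If $\{\omega_N\}$ is asymptotically $s$-optimal and $0<\ep<1/10$, then all but $o(N)$ points of $\omega_N$ are $(\delta_N,\ep)$-hexagonal.
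\end{theorem}

\section{Statement of the main result}\label{S3}

A \emph{periodic configuration} is a multiset $X=\{x_1,\dots,x_N\}+L$, where $L\subset\R^2$ is a lattice of covolume $|L|$. Its density is $N/|L|$.

\begin{theorem}\label{main}
Let $s\ge20$. Every periodic configuration $X$ of density $\rho$ satisfies
$$
\min_{y\in\R^2}U_s(y;X)\le\sigma_s^*\rho^{s/2}.
$$
Equality holds if and only if $X$ is congruent to $\rho^{-1/2}\Lambda$.
\end{theorem}

We prove a quantitative form of this theorem, which needs some notation. Let $\Lambda_0$ be the triangular lattice of side $\sqrt3$. Its triangles have circumradius $1$ and area $\Delta:=3\sqrt3/4$. Let $c$ be the center of one of them, and put $m:=U_s(c;\Lambda_0)$. Note that $m>3$. The cosets $\Lambda_0$ and $\Lambda_0\pm c$ together form a triangular lattice of side $1$, so
\begin{equation}\label{m}
\sigma_s^*=m\,(2\Delta)^{s/2}.
\end{equation}

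Let $X_0$ be the set of distinct points of $X$, let $N_0$ be their number modulo $L$, and let $N_1:=N-N_0$ count the surplus copies. Fix an $L$-invariant Delaunay triangulation of the plane with vertex set $X_0$. Thus no point of $X_0$ lies strictly inside the circumcircle of a triangle. Summing angles shows that there are $2N_0$ triangles modulo $L$.

For a triangle $T$, let $c_T$ be its circumcenter and $u_T$ its squared circumradius, and put
$$
a_T:=|T|/\Delta,\qquad q_T:=a_T/u_T.
$$
Then $q_T\le1$, with equality exactly when $T$ is equilateral. We omit the subscript when $T$ is fixed.

\begin{defin}
A triangle is \emph{regular} if $q\ge0.98$, $a\ge0.98$ and $u\le1.06$, and \emph{irregular} otherwise. We write $I$ for the number of irregular triangles modulo $L$, and $\sum_\reg$ for a sum over the regular triangles modulo $L$.
\end{defin}

\begin{theorem}\label{quant}
Let $s\ge20$, and let $X$ be a periodic configuration with $U_s(y;X)\ge m$ for all $y\in\R^2$. Then
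$$
2N-\frac{|L|}{\Delta}\ \ge\ 1.5\,N_1+0.003\,I+0.49\sum_\reg\big[(1-q_T)+(u_T-1)^2\big].
$$
\end{theorem}

\section{Comparison with energy asymptotics}\label{S4}

The minimal Riesz $s$-energy of $N$ points in the unit square is asymptotic to $C_{s,2}N^{1+s/2}$ for $s>2$ \cite{HS}. The recent preprint \cite{OAI1} on the universal optimality of $\Lambda$ gives $C_{s,2}=\zeta_\Lambda(s)$. The known link between the two problems is the inequality $\sigma_{s,2}\ge C_{s,2}$, which follows from \cite[Theorem 2.3]{ES}. It gives no upper bound for polarization, and we use no result on energy. For an upper bound one has to find, in every configuration, a point where the potential is small.

Our method borrows from several sources. Bounding the areas of Delaunay triangles is a standard way to prove Kershner's theorem; see \cite{FT}. Comparing defect-free patches with the lattice, and charging the long-range errors to the defects, follows the pattern of Theil's crystallization theorem \cite{Th}. First-order terms that cancel on summation are known there and elsewhere as discrete null Lagrangians. For Coulomb energies, see the computer-assisted Voronoi cell arguments in \cite{OAI2,MS}. Hexagonal stability statements such as Theorem~\ref{local} are known for other problems \cite{Gr}.

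\section{Proofs}\label{S5}

In Sections~\ref{S5}--\ref{S9} we prove Theorem~\ref{quant}. We assume its hypotheses and put $k:=s/2\ge10$. Sums over all triangles, vertices or edges are taken modulo $L$. A sum over the triangles seen from a fixed vertex runs over the whole plane.

The plan is as follows. In Section~\ref{S6} we test the potential at $c_T$, which bounds the area of $T$ by the contributions of the other points. We then collect these contributions point by point. Near irregular triangles they are offset by a loss of area (Section~\ref{S7}). Elsewhere they agree with those of the lattice up to a linear term, whose sum is zero, and a small quadratic term (Section~\ref{S8}).

We begin with three geometric lemmas. The \emph{power} of $x\in X_0$ with respect to $T$ is
$$
\Pi_T(x):=|x-c_T|^2-u_T\ge0.
$$
A \emph{corner} is a pair $(S,x)$, where $x$ is a vertex of the triangle $S$. Part (i) of the next lemma is well known \cite{Ed}.

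\begin{lemma}\label{power}
{\rm(i)} Along a ray from $x\in X_0$ that meets no other vertex, $\Pi_T(x)$ does not decrease from one triangle to the next.

{\rm(ii)} Let $(S,x)$ be a corner, and let $S'$ be the triangle across the edge opposite to $x$. Let $\alpha,\alpha'$ be the angles of $S,S'$ opposite to this edge. Then $\gamma:=(\alpha+\alpha')/2\le\pi/2$, and
$$
P(S,x):=\Pi_{S'}(x)\ge3\sqrt3\,a_S\cot\gamma.
$$
\end{lemma}

\begin{proof}
Let $T,T'$ share an edge of length $l$, with opposite angles $\alpha,\alpha'$. The Delaunay property gives $\alpha+\alpha'\le\pi$. The vector $c_{T'}-c_T$ is $\frac l2(\cot\alpha+\cot\alpha')$ times the unit normal pointing from $T$ to $T'$. The function $\Pi_{T'}-\Pi_T$ is affine and vanishes on the edge. So if $x$ lies on the side of $T$, at distance $h$ from the line of the edge, then
$$
\Pi_{T'}(x)-\Pi_T(x)=lh(\cot\alpha+\cot\alpha')\ge0.
$$
This proves (i). For (ii), use $\Pi_S(x)=0$, $lh=2\Delta a_S$, and
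$$
\cot\alpha+\cot\alpha'=\frac{\sin2\gamma}{\sin\alpha\sin\alpha'}\ge\frac{\sin2\gamma}{\sin^2\gamma}=2\cot\gamma.\qedhere
$$
\end{proof}

\begin{lemma}\label{shape}
{\rm(i)} Every angle $\alpha$ of a triangle satisfies $q\le0.77(1+\cos\alpha)$.

{\rm(ii)} The angles of a regular triangle lie between $51.5^\circ$ and $68.5^\circ$, and its altitudes are at least $1.36$. Its circumcenter lies inside it, at distance between $0.366\sqrt u$ and $0.65$ from each side.

{\rm(iii)} At most six regular triangles meet at a vertex. A vertex all of whose triangles are regular has degree six.
\end{lemma}

\begin{proof}
If the angles are $\alpha_1,\alpha_2,\alpha_3$, then
$$
\Delta q=2\sin\alpha_1\sin\alpha_2\sin\alpha_3\le\sin\alpha_1(1+\cos\alpha_1).
$$
Since $1/\Delta<0.77$, this gives (i). The function $\sin\alpha(1+\cos\alpha)/\Delta$ increases up to $60^\circ$ and then decreases. Its values at $51.5^\circ$ and $68.5^\circ$ are $0.977\ldots$ and $0.978\ldots$, which gives the bounds on the angles. An altitude of a regular triangle equals
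$$
\frac{\Delta\sqrt{aq}}{\sin\alpha}\ge\frac{0.98\,\Delta}{\sin68.5^\circ}>1.36,
$$
and the distance from the circumcenter to a side is $\sqrt u\cos\alpha$. Finally, (iii) follows from $5\cdot68.5<360<7\cdot51.5$.
\end{proof}

For $x\in X_0$, let $D_x$ be the graph distance from $x$, extended affinely to each triangle. The \emph{level} of $T$, as seen from $x$, is $\min_TD_x$. The \emph{depth} $\ell(x)$ is the least level of an irregular triangle, or $\infty$ if there is none. Thus all triangles of level less than $\ell(x)$ are regular, and all vertices with $D_x<\ell(x)$ have degree six. Put
$$
t_n:=1.32\,n+0.36.
$$

\begin{lemma}\label{dist}
Let $T$ have level $n$ as seen from $x$, and let $\ell=\ell(x)$.

{\rm(i)} If $1\le n<\ell$, then $|x-c_T|\ge t_n\sqrt{u_T}$.

{\rm(ii)} If $2\le\ell\le n$, then $\Pi_T(x)\ge\ell^2-1$.
\end{lemma}

\begin{proof}
On each triangle, $D_x$ is a constant, or a constant plus or minus a barycentric coordinate. Hence $|\nabla D_x|\le1/1.36$ on the set $\{D_x<\ell\}$, which is covered by regular triangles. Integrating along segments from $x$ gives
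\begin{equation}\label{lip}
|z-x|\ge1.36\min\{D_x(z),\ell\},\qquad z\in\R^2.
\end{equation}
In case (i), $T$ lies outside the open disk of radius $1.36n$ about $x$, and it contains the disk of radius $0.366\sqrt{u_T}$ about $c_T$. Since $1.36/\sqrt{1.06}>1.32$, the claim follows.

In case (ii), take a ray from $x$ that passes through the interior of $T$ and meets no other vertex. It first reaches $\{D_x=\ell\}$ when it leaves a regular triangle $T'$ through an edge on which $D_x=\ell$. Applying \eqref{lip} to the midpoint of this edge gives $|x-c_{T'}|\ge1.36\ell-0.65\ge1.03\ell$. By Lemma~\ref{power}(i),
$$
\Pi_T(x)\ge\Pi_{T'}(x)\ge(1.03\ell)^2-1.06\ge\ell^2-1.\qedhere
$$
\end{proof}

\section{An estimate for the area of a triangle}\label{S6}

Put $\lambda:=1/(km)$, so that $\lambda\le2/(3s)$. To each triangle we assign numbers $b$ and $\kappa$ as follows:
$$
\begin{array}{lll}
b:=q,&\kappa:=u^{k-1}/k,&T\text{ regular};\\[3pt]
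b:=a,&\kappa:=0,&T\text{ irregular},\ u\le1;\\[3pt]
b:=\min\{q,0.98\},\quad&\kappa:=\dfrac{1-b/a}{1-u^{-k}},\quad&T\text{ irregular},\ u>1.
\end{array}
$$
In both irregular cases $b=\min\{a,q,0.98\}$. For $x\in X_0$ define
$$
C(T,x):=\frac{a_T\kappa_T}{m}\,|x-c_T|^{-s},\qquad W(x):=\sum_{T\not\ni x}C(T,x).
$$
We also use the function
$$
\Psi(P):=0.224\,(1+P)^{-8}.
$$

The next lemma bounds $W$ one direction at a time. Let $f_x$ be the function equal to $C(T,x)/|T|$ on each triangle $T$.

\begin{lemma}\label{sector}
Let $x\in X_0$ and $P\ge0$. Let $E$ be a measurable subset of an angle of opening $\theta\le2\pi$ with vertex $x$. If almost every point of $E$ lies in a triangle with $\Pi_T(x)\ge P$, then
$$
\int_Ef_x\le\frac\theta\pi\,\Psi(P).
$$
\end{lemma}

\begin{proof}
Fix $T$ with $\Pi:=\Pi_T(x)\ge P$, and put $\bar u:=\max\{u,1\}$ and $t:=\bar u+\Pi$. We claim that
\begin{equation}\label{env}
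\kappa\,(u+\Pi)^{-k}\le(\bar u-0.888)\,t^{-10}.
\end{equation}
If $\kappa\ne0$, the left side is $(u/(u+\Pi))^k$ times either $1/(ku)$ or $(1-b/a)/(u^k-1)$. It decreases in $k$, so we may take $k=10$. If $T$ is regular and $u\le1$, it is at most $t^{-10}/9.8$, as required. For $u>1$ we need $\kappa\le u-0.888$, and there are three cases.
\begin{itemize}
\item $T$ is regular. Then $\kappa=u^9/10$ is convex in $u$, and the inequality holds at $u=1$ and at $u=1.06$, where $\kappa<0.169$.
\item $q<0.98$. Then $\kappa=(1-1/u)\big(1+1/(u^{10}-1)\big)\le u-0.9$.
\item $q\ge0.98$ and $u>1.06$. Then
$$
\kappa\le\frac{u-0.98}{u}+\frac{u-0.98}{u(u^{10}-1)}.
$$
The first term has derivative less than $1$, the second is decreasing, and their sum at $u=1.06$ is less than $0.171$.
\end{itemize}
This proves \eqref{env}.

Put $t_*:=1+P$ and $g(t):=(t-0.888\,t_*)\,t^{-10}$. The function $g$ decreases on $[t_*,\infty)$. Since $\bar u\le t-P$, the right side of \eqref{env} is at most $g(t)$. Every $z\in T$ satisfies $|z-x|\le\sqrt u+\sqrt{u+\Pi}\le2\sqrt t$. As $m>3$, we obtain
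$$
f_x(z)\le\frac1{3\Delta}\,g\big(\max\{t_*,|z-x|^2/4\}\big)
$$
almost everywhere on $E$. In polar coordinates,
$$
\int_Ef_x\le\frac{2\theta}{3\Delta}\Big(t_*g(t_*)+\int_{t_*}^\infty g\Big)
=\frac{2\theta}{3\Delta}\Big(0.112+\frac18-\frac{0.888}9\Big)t_*^{-8}.
$$
The last expression equals $(\theta/\pi)\cdot0.2230\ldots\cdot t_*^{-8}$.
\end{proof}

\begin{lemma}\label{area}
We have
$$
\frac{|L|}\Delta\le\sum_Tb_T+\sum_{x}W(x)+0.448\,N_1-\sum_\reg\big[\lambda(m-3)q_T+0.49(u_T-1)^2\big],
$$
where $x$ runs over $X_0$ modulo $L$.
\end{lemma}

\begin{proof}
Let $F:=U_s(c_T;X)-3u^{-k}$. This is the potential at $c_T$ of $X$ with one copy of each vertex of $T$ removed. By hypothesis, $F\ge m-3u^{-k}$.

If $T$ is irregular and $u>1$, then $F\ge m(1-u^{-k})$, so
$$
a-b\le\frac{a\kappa}mF.
$$
This also holds for irregular $T$ with $u\le1$, since both sides vanish.

If $T$ is regular, we use $m(u^k-1)\le u^kF-(m-3)$. The quantity $(u^k-1)/k$ is nondecreasing in $k$, so it is at least $(u-1)+\frac12(u-1)^2$. Multiplying by $q$ gives
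$$
a-b+\frac q2(u-1)^2\le\frac{a\kappa}mF-\lambda(m-3)q.
$$

Now sum over $T$, and use periodicity to interchange the sums over triangles and points. The first copy of $x$ contributes $W(x)$. Each surplus copy contributes $\int_{\R^2}f_x$, which is at most $2\Psi(0)=0.448$ by Lemma~\ref{sector}.
\end{proof}

\section{Contributions near irregular triangles}\label{S7}

Define
$$
\beta_T:=\begin{cases}0.995-b_T,&T\text{ irregular},\\0,&T\text{ regular},\end{cases}
\qquad
\widetilde\Psi(P):=\begin{cases}\Psi(P),&P<2,\\0,&P\ge2.\end{cases}
$$
Then $\beta_T\ge0.015$ for irregular $T$. Moreover, every angle $\alpha$ of every triangle satisfies
\begin{equation}\label{beta}
\beta_T\ge0.225-0.77\cos\alpha.
\end{equation}
For irregular $T$ this follows from $b\le q$ and Lemma~\ref{shape}(i). For regular $T$ the right side is negative.

\begin{lemma}\label{edge}
Let $(S,x)$ and $(S',x')$ be the two corners opposite to an edge, with angles $\alpha$ and $\alpha'$. Put $P:=P(S,x)$ and $P':=P(S',x')$. Then
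$$
\alpha\widetilde\Psi(P)+\alpha'\widetilde\Psi(P')\le\alpha\beta_S+\alpha'\beta_{S'}.
$$
\end{lemma}

\begin{proof}
Since $\Psi$ is convex and decreasing, and $\Psi(0.7)<0.0033$, we have
\begin{equation}\label{two}
\Psi(2.8r)\le\begin{cases}0.225-0.77r,&0\le r\le1/4,\\0.0033,&r\ge1/4.\end{cases}
\end{equation}
Assume that $\alpha\le\alpha'$, and put $\gamma:=(\alpha+\alpha')/2$. Call a triangle \emph{poor} if $b<0.54$. A poor triangle has $\beta>0.455>2\Psi(0)$. If $S$ is not poor, then $a_S\ge0.54$, and Lemma~\ref{power}(ii) gives $P\ge2.8\cos\gamma$. The same holds for $S'$ and $P'$.

\emph{Case 1: $\alpha'\le68.5^\circ$.} We show that $\widetilde\Psi(P)\le\beta_S$; the argument for $S'$ is identical. If $S$ is regular, then $P\ge3\sqrt3\cdot0.98\cot68.5^\circ>2$. If $S$ is poor, the claim is immediate. Otherwise $\Psi(P)\le0.0033\le\beta_S$ by \eqref{two}, because $\cos\gamma>1/4$.

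In the remaining cases $\alpha'>68.5^\circ$, so $S'$ is irregular.

\emph{Case 2: $S'$ is poor.} The left side is at most $2\alpha'\Psi(0)\le\alpha'\beta_{S'}$.

\emph{Case 3: $S$ is poor and $S'$ is not.} Here $\Psi(P)\le\beta_S$. Also $P'\ge2.8r$ with $r:=\max\{\cos\alpha',0\}$. By \eqref{beta}, \eqref{two} and $\beta_{S'}\ge0.015$, we get $\Psi(P')\le\beta_{S'}$.

\emph{Case 4: neither triangle is poor.} If $\cos\gamma\ge1/4$, the left side is at most $0.0066\,\alpha'\le\alpha'\beta_{S'}$. Suppose that $\cos\gamma<1/4$. Since the cosine is decreasing and $\gamma\le\pi/2$,
$$
\alpha\cos\alpha+\alpha'\cos\alpha'\le\gamma(\cos\alpha+\cos\alpha')\le2\gamma\cos\gamma.
$$
Hence \eqref{beta} and \eqref{two} give
$$
\alpha\beta_S+\alpha'\beta_{S'}\ge2\gamma\,(0.225-0.77\cos\gamma)\ge2\gamma\,\Psi(2.8\cos\gamma),
$$
and the last quantity is at least the left side.
\end{proof}

\begin{lemma}\label{near}
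We have
$$
\sum_{\ell(x)\le1}W(x)\le\sum_T\beta_T+2\Psi(2)\,\#\{x:\ell(x)\le1\}.
$$
\end{lemma}

\begin{proof}
Let $(S,x)$ be a corner with angle $\alpha$. Apply Lemma~\ref{sector} to the part of this angle that lies beyond $S$. By Lemma~\ref{power}(i), we may take $P=P(S,x)$. Since $\Psi\le\widetilde\Psi+\Psi(2)$, summing over the corners at $x$ gives
$$
W(x)\le\sum_{S\ni x}\frac\alpha\pi\,\widetilde\Psi(P(S,x))+2\Psi(2).
$$
Group all the corners in pairs according to the opposite edge. By Lemma~\ref{edge}, the sum of $(\alpha/\pi)\widetilde\Psi(P(S,x))$ over all corners is at most the sum of $(\alpha/\pi)\beta_S$. The latter equals $\sum_T\beta_T$.
\end{proof}

The threshold $s\ge20$ was chosen for this step. The constant $0.224$ in $\Psi$ has to be smaller than $1-1/\Delta\approx0.23$, the loss of area for half of an inscribed square.

\section{Contributions of lattice-like patches}\label{S8}

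We identify $\R^2$ with $\mathbb C$. A \emph{dart} is an oriented edge $e=(z_0,z_1)$. Its origin is $z_0$, its vector is $\vec e:=z_1-z_0$, and $T(e)$ is the triangle on its left. Let $\iota e$ be the reversed dart, and let $\tau e$ be the next dart counterclockwise with the same origin. Every word in $\iota$ and $\tau$ permutes the $6N_0$ darts modulo $L$, whatever the degrees of the vertices are. This is the source of the cancellation below.

For $1\le h\le n$ and a dart $e$, form the path $e_1,\dots,e_n$ given by
$$
e_1:=e,\qquad e_{j+1}:=\tau^3\iota e_j\quad(j\ne h),\qquad e_{h+1}:=\tau^2\iota e_h\quad(\text{if }h<n).
$$
Let $\mathsf v_{n,h}$ be the word with $\mathsf v_{n,h}e=\iota e_n$.

In $\Lambda_0$, this path runs straight except for at most one turn by $60^\circ$. As $h$ varies and $e$ runs over the six darts at $0$, its endpoints are exactly the vertices at graph distance $n$ from $0$. A triangle of $\Lambda_0$ of level $n\ge1$ contains such an endpoint, but not the preceding vertex of the path. It therefore has the form $T(\tau^j\mathsf v_{n,h}e)$ with $1\le j\le4$.

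The triangles of level $n$ form $2n+1$ orbits under the rotation by $60^\circ$ about $0$. Choose one word $\w=\tau^j\mathsf v_{n,h}$ for each orbit, and let $\WW_n$ be the set of chosen words. Each contains at most $3n+1$ letters $\tau$. Let $r_\w$ be the distance from $0$ to the centers of the triangles in the orbit, so that $r_\w\ge1.5n+0.5\ge t_n$. The centers of all triangles of $\Lambda_0$ form the cosets $\Lambda_0\pm c$, and six of them have level $0$. Hence
\begin{equation}\label{const}
6\sum_{n\ge1}\sum_{\w\in\WW_n}r_\w^{-s}=2(m-3).
\end{equation}
In particular $m-3<10^{-5}$, and so $\lambda(m-3)<10^{-6}$.

We now return to the triangulation of $X_0$.

\begin{lemma}\label{develop}
Let $x\in X_0$ and $n\ge1$.

{\rm(i)} If $n\le\ell(x)$, then every vertex with $D_x=n$ is the origin of $\mathsf v_{n,h}e$ for some $h$ and some dart $e$ at $x$.

{\rm(ii)} If $n<\ell(x)$, then every triangle of level $n$ equals $T(\w e)$ for some $\w\in\WW_n$ and some dart $e$ at $x$.

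{\rm(iii)} Modulo $L$, there are at most $3I$ vertices of depth $0$ and at most $18nI$ vertices of depth $n$.
\end{lemma}

\begin{proof}
Let $H_n$ be the hexagon formed by the triangles of $\Lambda_0$ of level less than $n$. For $n\le\ell(x)$ we construct an orientation-preserving simplicial map $\Phi$ from $H_n$ to our triangulation. It satisfies $\Phi(0)=x$ and is an isomorphism on the star of each interior vertex. We do not need it to be injective.

For $n=1$ such a map exists because $x$ has degree six. Suppose that $\Phi$ is defined on $H_n$ and $n<\ell(x)$. The image of a boundary vertex $v$ of $H_n$ has $D_x\le n$, and hence has degree six. The triangles of $H_n$ at $v$ form a fan, so $\Phi$ extends from this fan to the star of $v$ in exactly one way. Outside $H_n$, two such stars overlap only when their centers are consecutive on the boundary. They then share the outer triangle on the common edge, and the two extensions agree there. This defines $\Phi$ on $H_{n+1}$.

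The map $\Phi$ commutes with $\iota$, and with $\tau$ at interior vertices. It does not increase graph distances, and paths of length at most $n$ from $x$ lift to $H_n$. Thus a vertex with $D_x=n$ is the image of a vertex at distance exactly $n$ from $0$. If $n<\ell(x)$, a triangle of level $n$ is likewise the image of a triangle of level $n$ in $H_{n+1}$. So (i) and (ii) follow from the corresponding facts for $\Lambda_0$.

For (iii), there are at most $3I$ vertices of irregular triangles, and these are the vertices of depth $0$. If $\ell(x)=n$, then by (i) some dart $\mathsf v_{n,h}e$, with $e$ at $x$, has such a vertex as its origin. Its other end has $D_x<n$, so its left triangle is regular. By Lemma~\ref{shape}(iii), there are at most $18I$ darts with these two properties. Such a dart and the index $h$ determine $e$, and hence $x$.
\end{proof}

If $T(e)$ is regular, with $e=(z_0,z_1)$ and third vertex $z_2$, put
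$$
\eta(e):=\log\frac{z_2-z_0}{z_1-z_0}-\frac{\pi\ii}3,
$$
using the principal branch. If $T(e)$ is irregular, put $\eta(e):=0$.

\begin{lemma}\label{eta}
We have $\sum_e\eta(e)=0$ and $\sum_e|\eta(e)|^2\le6\sum_\reg(1-q_T)$.
\end{lemma}

\begin{proof}
Let a regular triangle have angles $\alpha_j=\pi/3+\ep_j$, so that $\ep_1+\ep_2+\ep_3=0$. By the law of sines, the values of $\eta$ at its three darts are
$$
\log\sin\alpha_2-\log\sin\alpha_3+\ii\ep_1
$$
and the two cyclic permutations of this expression. Their sum is zero. Since $\sum_{j<l}(\ep_j-\ep_l)^2=3\sum\ep_j^2$, the sum of their squared moduli is at most
$$
(1+3\cot^251.5^\circ)\sum\ep_j^2\le2.9\sum\ep_j^2.
$$
Finally, $(\log\sin)''\le-1$ gives $\log q\le-\frac12\sum\ep_j^2$. Hence $\sum\ep_j^2\le2(1-q)/0.98$.
\end{proof}

\begin{lemma}\label{taylor}
We have
$$
\sum_x\ \sum_{T:\ 1\le\mathrm{level}<\ell(x)}C(T,x)\le2N_0\lambda(m-3)+0.384\sum_\reg(1-q_T).
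$$
\end{lemma}

\begin{proof}
\emph{Step 1: a formula for the distance.} Fix $\w\in\WW_n$ and a dart $e$ whose origin $x$ has $\ell(x)>n$. Let $e_1,\dots,e_n$ be the corresponding path, let $y$ be its endpoint, and put $e^*:=\w e$ and $T:=T(e^*)$. The angle of $T$ opposite to $e^*$ is $\vartheta=\pi/3+\operatorname{Im}\eta(\iota\tau e^*)$. By the inscribed angle theorem, $\vec e^{\,*}=(1-\exp(2\ii\vartheta))(c_T-y)$. Therefore
$$
\frac{c_T-x}{c_T-y}=1+\big(1-\exp(2\ii\vartheta)\big)\sum_{j=1}^n\frac{\vec e_j}{\vec e^{\,*}}.
$$
All triangles at the vertices of the path are regular. So each letter $\tau$ of $\w$, acting on a dart $e'$, multiplies its vector by $\exp(\pi\ii/3+\eta(e'))$. Each letter $\iota$ multiplies it by $-1$. It follows that the last display equals
$$
Q_\w(e):=1+\sum_{\nu=1}^{2n}\xi_\nu\exp Z_\nu(e).
$$
Here the $\xi_\nu$ are unimodular constants depending only on $\w$. Each $Z_\nu(e)$ is a fixed real-linear function of $\eta(\w_1e),\dots,\eta(\w_{3n+3}e)$, and
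$$
|Z_\nu(e)|\le\mu_\w(e):=\sum_{j=1}^{3n+3}|\eta(\w_je)|.
$$
The list of words $\w_j$ depends only on $\w$. It has one entry for each letter $\tau$ of $\w$, and at least two further entries equal to $\iota\tau\w$.

We use these formulas to define $Q_\w(e)$ and $\mu_\w(e)$ for \emph{every} dart $e$. The case of $\Lambda_0$ shows that $Q^0:=1+\sum\xi_\nu$ has modulus $r_\w$. Put
$$
\Theta_\w(e):=r_\w^{-1}\operatorname{Re}\Big(\overline{Q^0}\sum_\nu\xi_\nu Z_\nu(e)\Big).
$$
Then $|\Theta_\w|\le2n\mu_\w$. Since each $\w_j$ permutes the darts, Lemma~\ref{eta} and the Cauchy--Schwarz inequality give
\begin{equation}\label{cancel}
\sum_e\Theta_\w(e)=0,\qquad\sum_e\mu_\w(e)^2\le6\,(3n+3)^2\sum_\reg(1-q_T).
\end{equation}

\emph{Step 2: a majorant.} We claim that for every dart $e$,
\begin{equation}\label{major}
\max\{|Q_\w(e)|,t_n\}^{-s}\le M_\w(e),
\end{equation}
where
$$
M_\w(e):=r_\w^{-s}-s\,r_\w^{-s-1}\Theta_\w(e)+4s^2n^2t_n^{-s-2}\mu_\w(e)^2.
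$$
We drop $\w$ and $e$ from the notation and put $t:=\max\{|Q|,t_n\}$. Recall that $t_n\le r$ and $t_n\le1.68n$.

Suppose that $\mu\le1/2$. Then $\exp\mu-1\le1.3\mu$ and $\exp\mu-1-\mu\le0.6\mu^2$. Hence
$$
|t-r|\le|Q-Q^0|\le2.6\,n\mu,\qquad
t-r\ge r^{-1}\operatorname{Re}(\overline{Q^0}Q)-r\ge\Theta-1.2\,n\mu^2.
$$
Taylor's formula on $[t_n,\infty)$ gives
\begin{align*}
t^{-s}&\le r^{-s}-sr^{-s-1}(t-r)+\tfrac12s(s+1)t_n^{-s-2}(t-r)^2\\
&\le r^{-s}-sr^{-s-1}\Theta+\big(2.02s+3.38s(s+1)\big)n^2t_n^{-s-2}\mu^2.
\end{align*}
The coefficient in parentheses is at most $4s^2$ for $s\ge20$. If $\mu>1/2$, then
$$
t^{-s}+sr^{-s-1}|\Theta|\le t_n^{-s}+2ns\mu\,t_n^{-s-1}\le(12+7s)\,n^2t_n^{-s-2}\mu^2.
$$
This proves \eqref{major}. In particular, $M_\w(e)>0$ for every dart.

\emph{Step 3: summation.} Let $T$ have level $n$ as seen from $x$, with $1\le n<\ell(x)$. By Lemma~\ref{develop}(ii), $T=T(\w e)$ for some $\w\in\WW_n$ and some dart $e$ at $x$. By Step 1 and Lemma~\ref{dist}(i), $|Q_\w(e)|=|x-c_T|/\sqrt{u_T}\ge t_n$. As $T$ is regular,
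$$
C(T,x)=\lambda q_T|Q_\w(e)|^{-s}\le\lambda M_\w(e).
$$
The pair $(\w,e)$ determines $(T,x)$, and all the $M_\w(e)$ are positive. So the sum in the lemma is at most $\lambda\sum_n\sum_{\w\in\WW_n}\sum_eM_\w(e)$, where $e$ now runs over all $6N_0$ darts. By \eqref{const}, \eqref{cancel} and $\lambda\le2/(3s)$, this is at most
$$
2N_0\lambda(m-3)+6K(s)\sum_\reg(1-q_T),
$$
where
$$
K(s):=24s\sum_{n\ge1}(2n+1)n^2(n+1)^2t_n^{-s-2}.
$$
Each term of $K(s)$ decreases for $s\ge20$. At $s=20$ the first term is $5760\cdot1.68^{-22}<0.0637$. The remaining terms add up to at most $2880\cdot1.32^{-22}\sum_{n\ge2}n^{-17}<10^{-4}$. Thus $K(s)<0.064$.
\end{proof}

\section{Proof of the main result}\label{S9}

\begin{proof}[Proof of Theorem~\ref{quant}]
Let $x$ have finite depth $\ell\ge2$. By Lemmas~\ref{dist}(ii) and~\ref{sector}, the triangles of level at least $\ell$ contribute at most $2\Psi(\ell^2-1)=0.448\,\ell^{-16}$ to $W(x)$. All other contributions to $\sum_xW(x)$ are covered by Lemmas~\ref{near} and~\ref{taylor}. By Lemma~\ref{develop}(iii), these tails and the last term in Lemma~\ref{near} add up to at most
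$$
0.448\Big(\frac{21}{3^8}+18\sum_{\ell\ge2}\ell^{-15}\Big)I\le0.0017\,I.
$$
Consequently,
$$
\sum_xW(x)\le\sum_T\beta_T+0.0017\,I+2N_0\lambda(m-3)+0.384\sum_\reg(1-q_T).
$$
Since there are $2N_0$ triangles, we also have
$$
\sum_T(b_T+\beta_T)=2N_0-0.005\,I-\sum_\reg(1-q_T)
$$
and
$$
2N_0-\sum_\reg q_T=I+\sum_\reg(1-q_T).
$$
Inserting these relations in Lemma~\ref{area}, and using $\lambda(m-3)<10^{-6}$, we obtain
$$
\frac{|L|}\Delta\le2N_0+0.448\,N_1-0.003\,I-0.6\sum_\reg(1-q_T)-0.49\sum_\reg(u_T-1)^2.
$$
Since $N=N_0+N_1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The inequality is invariant under dilations, so we may assume that $\min U_s(\cdot\,;X)=m$. Theorem~\ref{quant} gives $\rho\ge1/(2\Delta)$, and by \eqref{m} this is the required inequality. In the case of equality there are no repeated points, and all triangles are equilateral with circumradius $1$. Thus $X$ is congruent to $\Lambda_0$.

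For the converse we use Baernstein's theorem \cite{Bae}: for every $t>0$, the function $y\mapsto\sum_{v\in\Lambda_0}\exp(-t|y-v|^2)$ attains its minimum at the centers of the triangles of $\Lambda_0$. Integrating against $t^{s/2-1}\,dt/\Gamma(s/2)$ gives
\begin{equation}\label{bae}
\min_{y\in\R^2}U_s(y;\Lambda_0)=m,
\end{equation}
so equality holds for $\Lambda_0$.
\end{proof}

\section{Asymptotics and local structure on surfaces}\label{S10}

We use the fact that moving a point to its nearest point in a square does not increase its distance to any point of the square.

\begin{proof}[Proof of Theorem~\ref{constant}]
If $\omega_N\subset[0,1]^2$, then $\omega_N+\mathbb Z^2$ has density $N$, and its potential is everywhere at least $P_s([0,1]^2;\omega_N)$. By Theorem~\ref{main}, $\PP_s([0,1]^2;N)\le\sigma_s^*N^{s/2}$.

For the reverse inequality, take the points of $\Lambda_0$ within distance $\sqrt R$ of $[0,R]^2$, and move each to its nearest point in that square. Their number is $(1+o(1))R^2/(2\Delta)$ as $R\to\infty$. By \eqref{bae}, their potential on the square is at least $m-O(R^{1-s/2})$. Rescaling and using \eqref{BHRS} and \eqref{m}, we get $\sigma_{s,2}\ge\sigma_s^*$. The last assertion follows from \eqref{BHRS} in the form proved in \cite{ARVW}.
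\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Implied constants in the terms $O(\theta)$ below depend only on $s$. Constants $C_\ep$ may also depend on $\ep$.

\emph{Step 1: periodic configurations.} Let $X$ be as in Theorem~\ref{quant}, and put $E:=2N-|L|/\Delta$. Choose $\ep'>0$ so small that a regular triangle with $(1-q)+(u-1)^2\le\ep'$ has sides between $(1-\ep/2)\sqrt3$ and $(1+\ep/2)\sqrt3$, and altitudes at least $1.45$. Call a vertex \emph{sound} if it is not repeated and all its triangles are of this kind.

By Theorem~\ref{quant}, at most $C_\ep E$ points modulo $L$ are not sound. By Lemma~\ref{shape}(iii), each of them has at most six sound neighbors. So all but $C_\ep E$ points $x$ are sound and have only sound neighbors. For such an $x$, the argument for \eqref{lip} shows that every point other than $x$ and its six neighbors is at distance at least $2.9>1.6\sqrt3$ from $x$.

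\emph{Step 2: localization.} Fix a small $\theta>0$. Using $C^1$ charts, choose finitely many disjoint sets $\Gamma=\varphi(K)$ that cover $A$ except for a set of measure at most $\theta\HH_2(A)$. Here $K$ is a closed square, and $K'$ is the concentric square enlarged by the factor $1+\theta$. The map $\varphi$ is $(1+\theta)$-bi-Lipschitz from an open neighborhood of $K'$ onto a relatively open subset of $A$.

Fix one such $\Gamma$, and put $n:=N|K|/\HH_2(A)$. By the weak-star convergence proved in \cite{BHRS}, the set $\varphi(K')$ contains $(1+O(\theta))n$ points of $\omega_N$ for large $N$. The other points contribute $O(N)=o(N^{s/2})$ to the potential on $\Gamma$. Pull back the points in $\varphi(K')$, and move each to its nearest point in $K$. By Theorem~\ref{constant} and \eqref{m}, the resulting potential on $K$ is at least
$$
(1-O(\theta))\,\sigma_s^*\big(N/\HH_2(A)\big)^{s/2}=(1-O(\theta))\,m\,(\sqrt3/\delta_N)^s.
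$$
Repeat this configuration periodically, and dilate it by a suitable factor $(1-O(\theta))\sqrt3/\delta_N$. We obtain a configuration that satisfies the hypothesis of Theorem~\ref{quant} and has $E=O(\theta)n$. So Step 1 applies to all but $C_\ep\theta n$ of its points.

By weak-star convergence, only $o(N)$ of the pulled-back points lie within $2\delta_N$ of $\partial K$. For the other points of $K$, the $2\delta_N$-neighborhood is unaffected by the moving and the repetition. If $\theta$ is small in terms of $\ep$, it follows that all but $C_\ep\theta n+o(N)$ points of $\omega_N\cap\Gamma$ are $(\delta_N,\ep)$-hexagonal in $\omega_N$.

At most $\theta N+o(N)$ points of $\omega_N$ lie outside all the sets $\Gamma$. Summing over $\Gamma$, we find at most $C_\ep\theta N+o(N)$ exceptional points in total. Since $\theta$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
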